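\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\TL}{\mathbb T_L}
\newcommand{\ZL}{\mathbb Z_L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Hasselmann's law for 3D water waves]{A Justification of the Onset of Hasselmann's Energy Transfer Law for the 3D Full Water Wave Problem}
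\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider random solutions of steepness $\epsilon$ to the 3D gravity water wave problem in infinite depth, in a large periodic box where the total energy is large. Hasselmann predicted in 1962 that the spectrum of such a sea changes at the rate $\epsilon^4$ times a four-wave collision integral. We prove this for the full equations at all times $1\ll t\le\epsilon^{-2+\iota}$, for any $\iota>0$, and show that the solution exists that long with high probability. The kinetic time $\epsilon^{-4}$ is not reached. We construct a random approximate solution of arbitrarily high order. A change of variables reduces the quadratic terms in the remainder equation to one null form, which we remove by a truncated normal form in a scale of analytic spaces.
\end{abstract}

\maketitle

\section{Introduction}

The surface of a deep sea is modeled by the free boundary of an incompressible, irrotational ideal fluid acted on by gravity alone. We set gravity equal to one and let the motion be periodic in $x\in\TL=(\R/2\pi L\mathbb Z)^2$. If the fluid occupies $\{z<\eta(t,x)\}$ and $\psi$ is the trace of the velocity potential, then Euler's equations reduce \cite{Zak,CS} to
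\begin{equation}\label{WW}
\eta_t=G(\eta)\psi,\qquad
\psi_t=-\eta-\frac{|\nabla\psi|^2}2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .
\end{equation}
Here $G(\eta)$ is the Dirichlet--Neumann operator, $\eta$ has mean zero, and $\psi$ is taken modulo constants. We abbreviate \eqref{WW} by $U_t=\cN(U)$, $U=(\eta,\psi)$. Put $\omega(k)=|k|^{1/2}$, $\ZL=L^{-1}\mathbb Z^2\setminus\{0\}$, and
\[
c=\tfrac1{\sqrt2}\bigl(|D|^{-1/4}\eta+i|D|^{1/4}\psi\bigr)=\sum_{k\in\ZL}c_ke^{ik\cdot x}.
\]
Then $|c_k|^2$ is the wave action, and $\omega(k)|c_k|^2$ the quadratic energy, of the mode $k$.

We are interested in solutions describing a homogeneous random sea. Following Hasselmann, we take the free waves to be Gaussian and let them carry their bound harmonics:
\begin{equation}\label{data}
c(0)=\cC(b_0),\qquad b_0=\frac\epsilon L\sum_{k\in\ZL}\sqrt{n(k)}\,g_ke^{ik\cdot x}.
\end{equation}
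The $g_k$ are independent standard complex Gaussians, and $n\ge0$ is the spectrum. The map $\cC(b)=b+O(b^2)$ is the usual polynomial change of variables that removes the three-wave terms; see \eqref{Cdef}.

Formal calculations \cite{Has,Zak,Kra} predict that the spectrum changes at the rate $\epsilon^4\mathcal K(n)$, where
\begin{equation}\label{coll}
\mathcal K(n)(k)=4\pi\iint\mathsf T^2\,\bigl[n_2n_3(n_0+n_1)-n_0n_1(n_2+n_3)\bigr]\,
\delta(\omega_0+\omega_1-\omega_2-\omega_3)\,dk_2\,dk_3 .
\end{equation}
In this formula $k_0=k$, $k_1=k_2+k_3-k$, $n_i=n(k_i)$, $\omega_i=\omega(k_i)$, and $\mathsf T=\mathsf T(k_0,k_1,k_2,k_3)$ is the interaction coefficient \eqref{Tdef}. This law is the nonlinear source term in ocean wave forecasting \cite{Komen}. Its derivation assumes that a solution exists and is represented by its perturbation series over many wave periods. To justify it on a given time interval one has to
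\begin{itemize}
\item[(i)] sum the perturbation series to a high order and bound its residual;
\item[(ii)] show that $\epsilon^4t\,\mathcal K(n)$ dominates all other changes in the spectrum of that sum;
\item[(iii)] show that \eqref{WW}, \eqref{data} has a solution on the interval;
\item[(iv)] show that the remainder is much smaller than the effect found in (ii).
\end{itemize}

For the cubic Schr\"odinger equation this was done for times short of the kinetic time by Buckmaster, Germain, Hani and Shatah \cite{BGHS}, Collot and Germain \cite{CG}, and Deng and Hani \cite{DH1}. The kinetic time was reached in \cite{DH2}; see \cite{LS} for the equilibrium case. Those equations are semilinear, while \eqref{WW} is quasilinear and has quadratic terms. For one-dimensional interfaces, where four-wave transfer is absent, Deng, Ionescu and Pusateri \cite{DIP1,DIP2} proved long-time existence for random data of large total energy. They have also shown that the kinetic equation with collision term \eqref{coll} is locally well posed \cite{DIP3}. For two-dimensional interfaces, the long-time results \cite{Wu,Zheng,IPT} need a small Sobolev norm, whereas our data have $L^2$ norm of order $\epsilon L\gg1$. The theory \cite{ABZ} for data without decay is local in time. To our knowledge, \eqref{coll} has not previously been derived from \eqref{WW} on any time interval.

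For Steps (iii) and (iv) we take the central idea of Totz's justification \cite{Totz} of the modulation approximation. One compares the solution with an accurate approximation, and works in the coordinates of Wu \cite{Wu}, where the remaining quadratic terms are null forms. One then removes those terms from the remainder equation by a normal form built from the approximation.

Two difficulties arise for a random sea. First, the approximation is not concentrated at one wave number, and its Fourier transform is large in $\ell^1$. We therefore bound the normal form as a random matrix, by the method of moments. Bounds of this kind are used for the Schr\"odinger equation in \cite{CG,DH1}. They require only that the symbol be bounded, and the null structure supplies this. Second, the normal form loses half a derivative. We apply it only below the frequency $\epsilon^{-2+}$, where it is still a small perturbation of the identity. Above that frequency, a term of size $\epsilon|k|^{1/2}$ is at most $\epsilon^{2-}|k|$ and can be left in the equation. The remainder equation is then of first order with coefficients of size $\epsilon^{2-}$, and the abstract Cauchy--Kovalevskaya theorem solves it for a time $\epsilon^{-2+}$.

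Our main result is the following.

\begin{theorem}\label{main}
Let $n\ge0$ be continuous and compactly supported on $\R^2$, and let $0<\iota<1$, $\gamma\ge4$ and $A>0$. There are $N$ and $\epsilon_0>0$ such that, if $\epsilon<\epsilon_0$ and $\epsilon^{-4}\le L\le\epsilon^{-\gamma}$, there is an event $\mathcal E$ of probability at least $1-\epsilon^A$ with the following properties.
\begin{itemize}
\item[(a)] On $\mathcal E$, the problem \eqref{WW}, \eqref{data} has a solution $U$ on $[0,\epsilon^{-2+\iota}]$ which is real analytic in $x$.
\item[(b)] On $\mathcal E$ and on this interval, $\|U-\tilde U\|_{H^3}\le\epsilon^A$, where $\tilde U$ is the sum of the terms of degree at most $N$ in $b_0$ of the formal solution.
\item[(c)] Let $n_\epsilon(t,k)=\epsilon^{-2}L^2\,\E\bigl[1_{\mathcal E}|c_k(t)|^2\bigr]$. Fix $k\in\R^2\setminus\{0\}$, and let $k_L\in\ZL$ satisfy $|k_L-k|\le1/L$. Then
\begin{equation}\label{law}
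n_\epsilon(t,k_L)-n_\epsilon(0,k_L)=\epsilon^4t\,\bigl(\mathcal K(n)(k)+o(1)\bigr),
\end{equation}
where $o(1)\to0$ as $\epsilon+1/t\to0$, uniformly in $t\le\epsilon^{-2+\iota}$ and in $L$.
\end{itemize}
\end{theorem}

\begin{remark}
The spectrum in \eqref{law} is that of the physical unknowns $(\eta,\psi)$. Because of the bound harmonics, $n_\epsilon(0,k_L)$ differs from $n(k_L)$ by $O(\epsilon^2)$, so it is $n_\epsilon(0,k_L)$ that must be subtracted.
\end{remark}

\begin{remark}
The theorem justifies Hasselmann's transfer rate, up to almost the square root of the kinetic time. It does not derive the kinetic equation on times $t\sim\epsilon^{-4}$, when the spectrum has changed by a finite amount. That problem remains open. At $t\sim\epsilon^{-2}$ the nonlinear frequency shift stops being perturbative, and the expansion used here would have to be renormalized.
\end{remark}

Section 2 contains the estimates for the Dirichlet--Neumann operator and the definitions of $\cC$ and $\mathsf T$. Section 3 carries out Steps (i) and (ii). In Section 4 we derive the remainder equation and construct its normal form, and in Section 5 we solve it and prove Theorem \ref{main}.

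\section{The Governing Equations}

\subsection{Notation and Preliminaries}

Throughout, $\epsilon$ is small and
\[
\Lambda=|D|^{1/2},\qquad T_\epsilon=\epsilon^{-2+\iota},\qquad \mu=\epsilon^{1-\iota/4}.
\]
Implicit constants are independent of $\epsilon$, $L$ and $t$. In expressions $\epsilon^{\pm C}$ the exponent $C$ depends only on $\gamma$. We write $f^+=f$ and $f^-=\bar f$, so that $b^-_k=\overline{b_{-k}}$.

Let $|k|_1$ be the $\ell^1$ norm of $k$. For $0\le\theta\le10$ define
\[
\|f\|_{\theta,s}=\bigl\|e^{\theta|D|_1}\langle D\rangle^sf\bigr\|_{L^2(\TL)},\qquad
|f|_\theta=\sup_{x\in\TL,\ y\in[-\theta,\theta]^2}|f(x+iy)|,
\]
where $L^2$ refers to Lebesgue measure. The first norm is equivalent to $\sup_{y\in[-\theta,\theta]^2}\|f(\cdot+iy)\|_{H^s}$. Hence, by Cauchy's inequalities and the Sobolev embedding, uniformly in $L\ge1$,
\begin{equation}\label{prod}
\|fg\|_{\theta,s}\lesssim|f|_{\theta+1}\|g\|_{\theta,s}\ \ (0\le s\le3),\qquad
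\|fg\|_{\theta,\frac32}\lesssim\|f\|_{\theta,\frac32}\|g\|_{\theta,\frac32},\qquad
|f|_\theta\lesssim\|f\|_{\theta,\frac32}.
\end{equation}

A homogeneous map of degree $j$ is called \emph{regular} if it has the form
\[
F(b)_k=\sum_{\sigma\in\{\pm\}^j}\ \sum_{k_1+\dots+k_j=k}F_\sigma(k_1,\dots,k_j)\,b_{k_1}^{\sigma_1}\cdots b_{k_j}^{\sigma_j},\qquad k,k_i\in\ZL,
\]
with kernels that are independent of $L$ and bounded on bounded sets. Compositions of such multilinear maps are regular. We apply them only to trigonometric polynomials, so all sums are finite.

\begin{lemma}\label{denom}
Let $k_1,\dots,k_j$ be nonzero with sum zero, where $j=3$ or $4$. Unless $j=4$ and exactly two signs are positive, $|\sum\sigma_i\omega(k_i)|\ge\frac12\min\omega(k_i)$.
\end{lemma}

\begin{proof}
At most one sign differs from the others. Use the triangle inequality, the subadditivity of $\omega$, and $\sqrt a+\sqrt b-\sqrt{a+b}\ge(2-\sqrt2)\min(\sqrt a,\sqrt b)$.
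\end{proof}

\subsection{Analytic Estimates}

Let $\kappa(\alpha)=\alpha+\xi(\alpha)$ be a diffeomorphism of $\TL$ with Jacobian $J$. Define
\[
\cG[\xi,\zeta]\varphi=J\,\bigl(G(\zeta\circ\kappa^{-1})(\varphi\circ\kappa^{-1})\bigr)\circ\kappa,\qquad
\cN^\kappa(\zeta,\varphi)=\cN(\zeta\circ\kappa^{-1},\varphi\circ\kappa^{-1})\circ\kappa .
\]

\begin{proposition}\label{DN}
There is $\delta_0>0$ such that the following hold, uniformly in $L\ge1$ and $0\le\theta\le8$. Let $\zeta=\zeta_0+\zeta_1$.
\begin{itemize}
\item[(a)] $\cG[\xi,\zeta]$ extends holomorphically to the complex ball $|\nabla\xi|_{\theta+1}+|\nabla\zeta_0|_{\theta+1}+\|\zeta_1\|_{\theta,\frac52}<\delta_0$, and there $\|\cG[\xi,\zeta]\varphi\|_{\theta,\frac32}\lesssim\|\Lambda\varphi\|_{\theta,2}$.
\item[(b)] $\cN^\kappa$ is holomorphic on the same ball and in $\varphi$, and $\|\cN^\kappa(\zeta,\varphi)\|_{\theta,\frac32}\lesssim(1+\|\zeta_0\|_{\theta,\frac52}+\|\varphi\|_{\theta,\frac52})^2$.
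\item[(c)] The term $G_j(\eta)$ of degree $j$ in $G(\eta)$ satisfies $|\int\psi'G_j(\eta)\psi|\lesssim_j\|\nabla\eta\|_{L^\infty}^j\|\Lambda\psi\|_{L^2}\|\Lambda\psi'\|_{L^2}$.
\end{itemize}
\end{proposition}

\begin{proof}
Map $\mathbb H=\TL\times(-\infty,0)$ onto the fluid domain by
$\Theta=(\alpha+\xi,\ z+\zeta_0+e^{z\langle D\rangle}\zeta_1)$, and let $\mathsf A=\det(\nabla\Theta)(\nabla\Theta)^{-1}(\nabla\Theta)^{-T}$. The pullback $\Phi$ of the potential solves $\dv(\mathsf A\nabla\Phi)=0$ with $\Phi|_{z=0}=\varphi$, and $\cG\varphi=(\mathsf A\nabla\Phi)_3|_{z=0}$. Let $\Pi$ be the orthogonal projection in $L^2(\mathbb H)$ onto the gradients of functions vanishing at $z=0$. The weak form of the equation is $\Pi(\mathsf A\nabla\Phi)=0$, that is,
\begin{equation}\label{Neumann}
\nabla\Phi=\bigl(I+\Pi(\mathsf A-I)\bigr)^{-1}\nabla e^{z|D|}\varphi .
\end{equation}
We work in the norm $\|e^{\theta|D|_1}\cdot\|_{H^2(\mathbb H)}$. The projection $\Pi$ is bounded in it: $\Pi$ commutes with horizontal multipliers, and vertical derivatives are recovered from $\operatorname{curl}\Pi f=0$ and $\dv\Pi f=\dv f$. The norm of $\nabla e^{z|D|}\varphi$ is $\lesssim\|\Lambda\varphi\|_{\theta,2}$, and that of $\nabla e^{z\langle D\rangle}\zeta_1$ is $\lesssim\|\zeta_1\|_{\theta,\frac52}$. Since $H^2(\mathbb H)$ is an algebra, $\nabla\Theta-I$ is a multiplier of norm $O(\delta_0)$. Thus the power series for $\mathsf A$ and for \eqref{Neumann} converge, and the trace theorem gives (a).

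The first component of $\cN^\kappa$ is $J^{-1}\cG\varphi$. The second is given by \eqref{WW} with $(\nabla\kappa)^{-T}\nabla$ in place of $\nabla$. So (b) follows from (a) and \eqref{prod}. For (c), take $\xi=\zeta_1=0$ and expand $\int\psi'G\psi=\int_{\mathbb H}\mathsf A\nabla\Phi\cdot\nabla e^{z|D|}\psi'$, using \eqref{Neumann} in $L^2(\mathbb H)$.
\end{proof}

\subsection{Reformulation without Three-Wave Terms}

Let $H$ be the mean value over $\TL$ of $\frac12(\psi G(\eta)\psi+\eta^2)$. Then \eqref{WW} reads $\partial_tc_k=-i\,\partial H/\partial\bar c_k$ \cite{Zak}. Write $H=\sum_{j\ge2}H_j$, and write the corresponding vector field as $\sum_{j\ge1}X_j(c)$, with $X_1=-i\Lambda$. By \cite{CS},
\begin{equation}\label{G1}
G_1(\eta)\psi=-\dv(\eta\nabla\psi)-|D|(\eta|D|\psi),
\end{equation}
and $H_4$ is the mean of $\frac12(\eta|D|\psi)\bigl(|D|(\eta|D|\psi)+\eta\Delta\psi\bigr)$.

Let $\{F,F'\}=-i\sum_k(F_{c_k}F'_{\bar c_k}-F_{\bar c_k}F'_{c_k})$. By Lemma \ref{denom} there is a unique cubic form $\chi$ with $\{\chi,H_2\}=H_3$. Set
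\begin{equation}\label{Cdef}
X=-i\,\partial\chi/\partial\bar c,\qquad \cC(b)=b+X(b)+\tfrac12dX(b)[X(b)],\qquad \cZ=H_4+\tfrac12\{H_3,\chi\}.
\end{equation}
The coefficient $\mathsf T$ is defined by writing the part of $\cZ$ with two conjugated factors as
\begin{equation}\label{Tdef}
\frac12\sum_{k_0+k_1=k_2+k_3}\mathsf T(k_0,k_1,k_2,k_3)\,\bar b_{k_0}\bar b_{k_1}b_{k_2}b_{k_3},
\end{equation}
with $\mathsf T$ symmetric in $(k_0,k_1)$ and in $(k_2,k_3)$. This is the Hamiltonian form \cite{Zak,Kra} of Hasselmann's coefficient.

\begin{proposition}\label{birk}
The maps $X_j$ are regular with imaginary kernels, and $\cC$ is regular with real kernels. As formal power series, $c=\cC(b)$ transforms \eqref{WW} into
\begin{equation}\label{beq}
b_t=-i\Lambda b+\sum_{j\ge3}N_j(b),\qquad N_3=-i\,\partial\cZ/\partial\bar b,
\end{equation}
where the $N_j$ are regular with imaginary kernels. The coefficient $\mathsf T$ is real and continuous, and is unchanged when $(k_0,k_1)$ and $(k_2,k_3)$ are exchanged.
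\end{proposition}

\begin{proof}
We have $\eta_k=2^{-1/2}|k|^{1/4}(c_k^++c_k^-)$ and $\psi_k=-i2^{-1/2}|k|^{-1/4}(c_k^+-c_k^-)$. Polarizing Proposition \ref{DN}(c) shows that the coefficients of $H_j$ are bounded on bounded sets. They are real, because $H_j$ is even in $\psi$ and invariant under $x\mapsto-x$.

In $H_3$, let $k,k'$ be the frequencies of $\psi$ and $l=-k-k'$ that of $\eta$. By \eqref{G1} the coefficient contains the factor
$|k||k'|+k\cdot k'$, which lies between $0$ and $\min(2|k||k'|,\frac12|l|^2)$. It is therefore $O(k_{\min}^{3/4}k_{\max})$, where $k_{\min}$ and $k_{\max}$ are the smallest and largest of $|k|,|k'|,|l|$. By Lemma \ref{denom}, the coefficient of $\chi$ is imaginary and $O(k_{\min}^{1/4}k_{\max})$. Both extend continuously by zero to $k_{\min}=0$. This proves the claims on $\cC$ and, with the formula for $H_4$ and the fact that $\cZ$ is real valued, those on $\mathsf T$.

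The transformed vector field is $d\cC(b)^{-1}\sum_jX_j(\cC(b))$, so its terms are regular with imaginary kernels. Through degree three, $\cC$ agrees with the time-one flow of $\chi$. That flow is symplectic and takes $H$ to $H_2+\cZ$ plus terms of degree at least five. This gives \eqref{beq}.
\end{proof}

\section{The Formal Calculation of the Approximate Solution and Its Spectrum}

\subsection{Random Polynomials}

A \emph{random polynomial of size $\epsilon^j$} is a sum of boundedly many terms
\[
L^{-d}\sum_{l_1,\dots,l_d\in\ZL}h(t;l_1,\dots,l_d)\,g_{l_1}^{\sigma_1}\cdots g_{l_d}^{\sigma_d}\,e^{i(l_1+\dots+l_d)\cdot x},
\]
where $d$ is bounded, $h$ is deterministic and supported in a fixed ball, and $|\partial_t^ih|\lesssim_i\epsilon^j$ on $[0,T_\epsilon]$. The size is preserved by $\partial_t$, by conjugation, and by locally bounded Fourier multipliers. Sizes multiply under regular multilinear maps. For a symbol $q(l,k)$ define
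\[
\Op(f,q)e^{ik\cdot x}=\sum_lf_l\,q(l,k)\,e^{i(k+l)\cdot x}.
\]
We say that an event is \emph{overwhelmingly likely} if, for each $A$, it fails with probability at most $\epsilon^A$ once $\epsilon$ is small.

\begin{lemma}\label{random}
Let $f$ be a random polynomial of size $\epsilon^j$. Let $q$ be deterministic, zero for $|k|>\epsilon^{-2}$, and uniformly bounded for bounded $l$. It is overwhelmingly likely that, for all $t\in[0,T_\epsilon]$, $\theta\in[0,1]$, $s\in[0,3]$ and all $u$,
\[
|f|_{10}\le\epsilon^{j-\iota/4},\qquad\|\Op(f,q)u\|_{\theta,s}\le\epsilon^{j-\iota/4}\|u\|_{\theta,s}.
\]
\end{lemma}

\begin{proof}
By Wick's formula,
\begin{equation}\label{wick}
L^{-d}\sum_{|l_1|,\dots,|l_d|\le R}\bigl|\E\,g_{l_1}^{\sigma_1}\cdots g_{l_d}^{\sigma_d}\bigr|\lesssim_{d,R}1 .
\end{equation}
Hence $\E|f(t,x+iy)|^{2p}\lesssim_p\epsilon^{2pj}$. Conjugating $\Op(f,q)$ by $e^{\theta|D|_1}\langle D\rangle^s$ gives an operator $S$ of the same kind, since $l$ is bounded. The trace of $(S^*S)^p$ is a sum over $O(L^2\epsilon^{-4})$ frequencies $k$. Each summand is a sum of products of $2p$ Fourier coefficients of $f$ or $\bar f$, with bounded deterministic weights. So \eqref{wick} gives $\E\operatorname{tr}(S^*S)^p\lesssim_p\epsilon^{2pj-C}$.

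The same bounds hold for first derivatives in the parameters $(t,x,y)$, respectively $(t,\theta,s)$. These range over boxes with sides at least one and volume at most $\epsilon^{-C}$. By the embedding $W^{1,2p}\subset L^\infty$ for large $p$, the suprema of $|f|$ and of $\|S\|$ have $2p$-th moments $\lesssim_p\epsilon^{2pj-C}$, with $C$ independent of $p$. Now apply Chebyshev's inequality.
\end{proof}

\subsection{The Approximate Solution and Its Residual}

Let $b=\sum_db^{(d)}$ be the formal solution of \eqref{beq} with data $b_0$, graded by the degree in $b_0$. Thus $b^{(1)}=e^{-it\Lambda}b_0$, and for $d\ge2$
\[
b^{(d)}(t)=\int_0^te^{-i(t-s)\Lambda}\sum_{j\ge3}\ \sum_{d_1+\dots+d_j=d}N_j(b^{(d_1)},\dots,b^{(d_j)})\,ds .
\]
Since $j\ge3$, induction shows that $b^{(d)}$ is a random polynomial of size
\begin{equation}\label{size}
\epsilon^dT_\epsilon^{(d-1)/2}=\epsilon^{1+\iota(d-1)/2}.
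\end{equation}
The same holds for the term $c^{(d)}$ of degree $d$ in $\cC(b)$. For $N\ge3$ put $\tilde c=\sum_{d\le N}c^{(d)}$, and let $\tilde U=(\tilde\eta,\tilde\psi)$ correspond to $\tilde c$. Then $\tilde c(0)=\cC(b_0)$. The series $\sum c^{(d)}$ solves $c_t=\sum X_j(c)$ degree by degree, so
\begin{equation}\label{almostfree}
\tilde c\ \text{ has size }\epsilon,\qquad \tilde c_t+i\Lambda\tilde c\ \text{ has size }\epsilon^2 .
\end{equation}
Define
\[
\xi=\nabla|D|^{-1}\tilde\eta,\qquad \Res=\tilde U_t-\cN(\tilde U),
\]
where the second component of $\Res$ is normalized to have mean zero.

\begin{proposition}\label{approx}
Given $M\ge2$, let $N$ be sufficiently large. It is overwhelmingly likely that on $[0,T_\epsilon]$
\begin{gather}
|\partial_t^if|_{10}\le\mu\qquad\text{for }i\le2\text{ and }f=\tilde\eta,\ \nabla\tilde\eta,\ \nabla\tilde\psi,\ \xi,\ \nabla\xi,\label{a1}\\
|\xi_t-\nabla\tilde\psi|_{10}+\bigl|\tilde\eta_{tt}+|D|\tilde\eta\bigr|_{10}\le\mu^2,\label{a2}\\
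\|\Res\|_{8,\frac32}+\|\partial_t\Res\|_{8,\frac32}\le\epsilon^M.\label{a3}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{almostfree}, the functions in \eqref{a1} have size $\epsilon$ and those in \eqref{a2} have size $\epsilon^2$, so Lemma \ref{random} applies.

The function $\tilde c_t-\sum_{j\le N}X_j(\tilde c)$ contains only terms of degree greater than $N$ in $b_0$. By \eqref{size} it has size $\epsilon^{\iota N/2}$. Passing to $(\eta,\psi)$ and to the norm in \eqref{a3} costs a factor $\epsilon^{-C}$.

It remains to bound the Taylor terms of $\cN(\tilde U)$ of degree $j>N$. By \eqref{a1} and Proposition \ref{DN}(b) with $\kappa$ the identity, the map $(z,z')\mapsto\cN(z(\tilde U+z'\tilde U_t))$ is holomorphic for $|z|\le\delta_0/(4\mu)$, $|z'|\le1$. It is bounded there by $\epsilon^{-C}$ in $\|\cdot\|_{8,\frac32}$. By Cauchy's inequalities, the term of degree $j$ and its time derivative are bounded by $\epsilon^{-C}(4\mu/\delta_0)^j$. Summing over $j>N$ gives \eqref{a3}.
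\end{proof}

\subsection{The Resonant Set}

Fix $k\ne0$ and signs $\sigma_1,\sigma_2,\sigma_3$. On the four-dimensional space $k_1+k_2+k_3=k$ consider
\begin{equation}\label{Omega}
\Omega=\omega(k)-\sigma_1\omega(k_1)-\sigma_2\omega(k_2)-\sigma_3\omega(k_3).
\end{equation}

\begin{lemma}\label{resonant}
If exactly one $\sigma_i$ is negative and $f$ is continuous with compact support, then the image of $f\,dk_2\,dk_3$ under $\Omega$ has a continuous density. For all other signs, $\Omega^{-2}$ is locally integrable.
\end{lemma}

The value of this density at $0$ is the meaning of the integral in \eqref{coll}.

\begin{proof}
The second claim follows from Lemma \ref{denom}, since $|l|^{-1}$ is locally integrable on $\R^2$. For the first, take $\sigma_1=-$ and localize $f$ by a partition of unity. Near a point where $\Omega$ is smooth and $\nabla\Omega\ne0$, use $\Omega$ as a coordinate.

Since $\nabla\omega$ is injective, the only critical point is $k_2=k_3=-k_1=k$. There $\Omega=(k_2-k)\cdot\nabla^2\omega(k)(k_3-k)$ up to third order, and $\nabla^2\omega(k)$ is invertible. By the Morse lemma, $\Omega=|u|^2-|v|^2$ in suitable coordinates $u,v\in\R^2$. In the variables $r=|u|^2$, $r'=|v|^2$ the measure becomes $\tilde f(r,r')\,dr\,dr'$, with $\tilde f$ continuous on the closed quadrant. Its image under $r-r'$ has a continuous density.

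Finally, suppose that some $k_i$ vanishes at the point. Take $k_i$ and one other frequency as coordinates, in such a way that the third is nonzero. Write $k_i=r^2(\cos\phi,\sin\phi)$. Then $\partial_r\Omega=-\sigma_i+O(r)$, so $\Omega$ may replace $r$ as a variable. The Jacobian $2r^3$ vanishes at $r=0$, so the new integrand is continuous when extended by zero.
\end{proof}

\subsection{The Spectrum of the Approximate Solution}

We use a time-ordered expansion, as in \cite{LS}. On our time scale it is enough to exploit the oscillation at the first interaction.

\begin{proposition}\label{spectrum}
Let $\tilde n(t)=\epsilon^{-2}L^2\E|\tilde c_{k_L}(t)|^2$. If $N$ is sufficiently large, then in the limit described in Theorem \ref{main}(c),
\[
\tilde n(t)-\tilde n(0)=\epsilon^4t\,(\mathcal K(n)(k)+o(1)).
\]
\end{proposition}

\begin{proof}
Assume $t\ge2$. Expand $\cO(b)=|\cC(b)_{k_L}|^2=\sum_d\cO_d$ by degree, so that $\cO_2=|b_{k_L}|^2$. For a polynomial $P$ put $\cU_sP(b)=P(e^{-is\Lambda}b)$ and $\cD_jP=dP[N_j]$. Iterating Duhamel's formula shows that the formal series $\cO(b(t))$ is the sum of the terms
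\[
\int_{s_0+\dots+s_m=t,\ s_i\ge0}\bigl(\cU_{s_m}\cD_{j_m}\cdots\cU_{s_1}\cD_{j_1}\cU_{s_0}\cO_d\bigr)(b_0),\qquad j_i\ge3 .
\]
This series agrees with $|\tilde c_{k_L}|^2$ through degree $N+1$. By \eqref{size} and \eqref{wick}, the rest of $|\tilde c_{k_L}|^2$ contributes $O(\epsilon^{\iota N/2-C})=O(\epsilon^5)$ to $\tilde n$. So there are finitely many terms to consider.

Let $I$ be $\epsilon^{-2}L^2$ times the expectation of one of them. It vanishes unless its degree is even, say $2\nu+2=d+\sum(j_i-1)$. Then $m\le\nu$, with equality only if $d=2$ and every $j_i=3$. The law of $b_0$ is invariant under $e^{-is\Lambda}$, so $\cU_{s_m}$ can be dropped. In particular the terms with $m=0$ do not depend on $t$, while those with $m\ge1$ vanish at $t=0$. Let $m\ge1$.

By Wick's formula, $I$ is a sum over pairings of the $2\nu+2$ Gaussians. Each pair has one frequency and contributes a factor $O(\epsilon^2L^{-2})$. The Gaussians coming from $\cC(b)_{k_L}$ have total frequency $k_L\ne0$. So some pair joins one of them to a Gaussian coming from the conjugate factor, and the frequency of that pair is determined by the others. A pairing thus contributes
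\begin{equation}\label{pairing}
\epsilon^{2\nu}L^{-2\nu}\sum_{l_1,\dots,l_\nu}h(l_1,\dots,l_\nu)\int_{s_0+\dots+s_m=t}e^{i(s_0\Omega_0+\dots+s_{m-1}\Omega_{m-1})} .
\end{equation}
By Proposition \ref{birk}, $h$ is bounded, is supported in a fixed ball, and takes values in $i^m\R$. Each $\Omega_i$ is a signed sum of values of $\omega$ at integer combinations of $k_L,l_1,\dots,l_\nu$. Since $\omega$ is H\"older continuous of order $\frac12$, moving these variables by $O(1/L)$ changes $t\Omega_i$ by
\begin{equation}\label{cell}
O(tL^{-1/2})=O(\epsilon^\iota).
\end{equation}
This lets us replace $k_L$ by $k$, and sums by integrals, below.

\smallskip
\textbf{(1) The terms with $m<\nu$.} If $\nu\ge3$, then $|I|\lesssim\epsilon^{2\nu}t^{\nu-1}\le\epsilon^{4+\iota}t$. Otherwise $\nu=2$ and $m=1$. Then $h$ is imaginary while $I$ is real, so only $\int_0^t\sin(s\Omega_0)\,ds$ survives in \eqref{pairing}. Its modulus is $t\Psi(t\Omega_0)$, where $\Psi(\tau)=(1-\cos\tau)/|\tau|$ is bounded and Lipschitz. By \eqref{cell}, each pairing contributes at most a constant times
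\[
\epsilon^4t\Bigl(\int_{|l_1|,|l_2|\lesssim1}\Psi(t\Omega_0)\,dl_1dl_2+\epsilon^\iota\Bigr).
\]
For every real $\lambda$, including $\lambda=0$, we have $\Psi(t\lambda)\to0$ as $t\to\infty$. So $I=o(\epsilon^4t)$ by dominated convergence.

\smallskip
\textbf{(2) The first interaction when $m=\nu$.} Here $\Omega_0=0$, and the first operation produces
\begin{equation}\label{first}
\cD_3\cO_2=2\im\sum_\sigma\sum_{k_1+k_2+k_3=k_L}\cZ_\sigma(k_1,k_2,k_3)\,\bar b_{k_L}b_{k_1}^{\sigma_1}b_{k_2}^{\sigma_2}b_{k_3}^{\sigma_3},
\end{equation}
with $\cZ_\sigma$ real. The monomials $|b_{k_L}|^2|b_l|^2$ are real, so we delete them from \eqref{first}. No other monomial has nonzero expectation, hence $I=0$ for $\nu=1$.

Let $\nu\ge2$. Up to sign, $\Omega_1$ is the function $\Omega$ of \eqref{Omega} at $k_L$. The later operations turn each of the four factors in \eqref{first} into a group of Gaussians. A pairing defines a graph whose vertices are the four groups and whose edges are the pairs. Each connected component has total frequency zero, so no vertex is isolated. There are two cases.

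If the graph is connected, fix $(k_1,k_2,k_3)$ and choose a spanning tree. The frequencies of its three edges are determined by those of the other $\nu-2$ edges. So for $F\ge0$,
\begin{equation}\label{conn}
L^{-2\nu}\sum|h|\,F(\Omega)\lesssim L^{-4}\sum_{|k_2|,|k_3|\lesssim1}F(\Omega).
\end{equation}

Otherwise the graph has two components with two vertices each. After relabeling, $k_1=k_L$ and $k_3=-k_2$. The same argument gives
\begin{equation}\label{split}
L^{-2\nu}\sum|h|\,F(\Omega)\lesssim L^{-2}\sum_{|k_2|\lesssim1}F(\Omega),\qquad
\Omega=(1-\sigma_1)\omega(k_L)-(\sigma_2+\sigma_3)\omega(k_2).
\end{equation}
The numbers $1-\sigma_1$ and $\sigma_2+\sigma_3$ are not both zero, because those monomials were deleted.

\smallskip
\textbf{(3) The terms with $m=\nu\ge3$.} Integrate first in $s_1$, keeping $s_0+s_1$ fixed. This bounds the time integral in \eqref{pairing} by a constant times $t^{\nu-1}F(\Omega)$, where $F(\lambda)=t\langle t\lambda\rangle^{-1}$. The right side of \eqref{conn} is $O(\log t)$ by \eqref{cell} and Lemma \ref{resonant}. The right side of \eqref{split} is $O(\log t)$ by \eqref{cell} and polar coordinates. Hence
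\[
|I|\lesssim\epsilon^{2\nu}t^{\nu-1}\log t\lesssim\epsilon^{4+\iota}t\log(1/\epsilon)=o(\epsilon^4t).
\]

\smallskip
\textbf{(4) The term with $m=\nu=2$.} Now $h$ is real, so the time integral may be replaced by
\[
\int_0^t(t-s)\cos(s\Omega)\,ds=\frac{1-\cos t\Omega}{\Omega^2}\lesssim t^2\langle t\Omega\rangle^{-2}.
\]
Only one of the four factors in \eqref{first} has been expanded. In the case \eqref{split}, one component therefore consists of two single Gaussians, which must have opposite signs. So $|\Omega|$ equals $2\omega(k_L)$ or $2\omega(k_2)$. Then $\Omega^{-2}$ is locally integrable in $k_2$, and these pairings contribute $O(\epsilon^4)$. By Lemma \ref{resonant}, so do the connected pairings unless exactly one $\sigma_i$ is negative.

The remaining part of \eqref{first} is $2\im\sum\mathsf T\,\bar b_{k_0}\bar b_{k_1}b_{k_2}b_{k_3}$, where now $k_0=k_L$ and $k_0+k_1=k_2+k_3$. Apply $\cD_3$ to one of the four factors. In a connected pairing, the other three are paired with the three new factors, and this can be done in two ways. Hence the connected part of $\E\,\cD_3(\bar b_{k_0}\bar b_{k_1}b_{k_2}b_{k_3})$ equals
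\[
2i\,\epsilon^6L^{-6}\,\mathsf T\,\mathsf n,\qquad \mathsf n=n_2n_3(n_0+n_1)-n_0n_1(n_2+n_3).
\]
With $\Omega=\omega_0+\omega_1-\omega_2-\omega_3$ we obtain
\[
I=4\epsilon^4t\,L^{-4}\sum_{k_2,k_3}\mathsf T^2\,\mathsf n\,\frac{1-\cos t\Omega}{t\Omega^2}+O(\epsilon^4).
\]
Restoring the $O(L^2)$ omitted lattice points costs $O(\epsilon^4t^2L^{-2})=O(\epsilon^4)$. The function $\mathsf T^2\mathsf n$ is continuous and compactly supported. The function $(1-\cos\tau)/\tau^2$ and its derivative are $O(\langle\tau\rangle^{-2})$, and its integral is $\pi$. By \eqref{cell} and Lemma \ref{resonant}, $L^{-4}\sum$ differs from the integral at $k_0=k$ by $o(1)$. By the continuity of the density in that lemma, the integral tends to $\pi\iint\mathsf T^2\mathsf n\,\delta(\Omega)\,dk_2dk_3$. Thus $I=\epsilon^4t(\mathcal K(n)(k)+o(1))$.
\end{proof}

\section{The Remainder and Its Estimates}

In this section $M$ is large in terms of $\gamma$, $0<\theta\le1$, and \eqref{a1}--\eqref{a3} are assumed.

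\subsection{The Remainder Equation in the New Coordinates}

Associate to $\tilde U$ the quantities
\[
B=\frac{G(\tilde\eta)\tilde\psi+\nabla\tilde\eta\cdot\nabla\tilde\psi}{1+|\nabla\tilde\eta|^2},\qquad
V=\nabla\tilde\psi-B\nabla\tilde\eta,\qquad a=1+B_t+V\cdot\nabla B .
\]
Write $U=\tilde U+r$, so that $r_t=d\cN(\tilde U)r+S$ and $r(0)=0$, where
\[
S=\cN(\tilde U+r)-\cN(\tilde U)-d\cN(\tilde U)r-\Res .
\]
We use the shape derivative formula $d_\eta G[r_1]\tilde\psi=-G(Br_1)-\dv(Vr_1)$ and Alinhac's good unknown $r_*=r_2-Br_1$, as in Lannes \cite{Lannes}. They give
\[
d\cN_1\,r=G(\tilde\eta)r_*-\dv(Vr_1),\qquad
d\cN_2\,r=-r_1-V\cdot\nabla r_2+BV\cdot\nabla r_1+B\,d\cN_1\,r ,
\]
and therefore
\[
\partial_tr_1+\dv(Vr_1)=G(\tilde\eta)r_*+S_1,\qquad
\partial_tr_*+V\cdot\nabla r_*+ar_1=S_2-BS_1 .
\]

The transport by $V$ is too large for our purposes. We remove it with $\kappa=\alpha+\xi(t,\alpha)$, which is the leading order of Wu's change of variables. Put $p=J\,r_1\circ\kappa$ and $w=r_*\circ\kappa$. Then $p$ has mean zero, and we normalize $w$ in the same way. The equations become
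\begin{equation}\label{pw}
\begin{aligned}
p_t+\dv(\mathbf vp)&=\cG[\xi,\tilde\eta\circ\kappa]w+J\,S_1\circ\kappa,\\
w_t+\mathbf v\cdot\nabla w+\mathfrak ap&=(S_2-BS_1)\circ\kappa\quad\text{modulo constants},
\end{aligned}
\end{equation}
where $\mathbf v=(\nabla\kappa)^{-1}(V\circ\kappa-\xi_t)$ and $\mathfrak a=J^{-1}a\circ\kappa$.

\begin{lemma}\label{coeff}
We have $|B\circ\kappa|_3\lesssim\mu$ and $|\mathbf v|_3+|\mathfrak a-1|_3\lesssim\mu^2$. Moreover $\cG[\xi,\tilde\eta\circ\kappa]=|D|+\cG_1+\cG_2$, where
\begin{equation}\label{Gj}
\|\cG_jw\|_{\theta,\frac32}\lesssim\mu^j\|\Lambda w\|_{\theta,2}\qquad(j=1,2)
\end{equation}
and $\cG_1=\Op(\tilde\eta,\mathfrak g)$ with
\begin{equation}\label{null}
|\mathfrak g(l,k)|\le4|l|\min(|k|,|k+l|).
\end{equation}
\end{lemma}

\begin{proof}
Since $G(\tilde\eta)\tilde\psi=\tilde\eta_t-\Res_1$, Proposition \ref{approx} gives $B=O(\mu)$ and
\[
V=\xi_t+O(\mu^2),\qquad a=1-|D|\tilde\eta+O(\mu^2),\qquad J=1+\dv\xi+O(\mu^2)=1-|D|\tilde\eta+O(\mu^2)
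\]
in the norm $|\cdot|_7$. Also $|f\circ\kappa-f|_5\lesssim\mu|f|_7$ for any $f$. This proves the first claims.

Let $\cG_1$ be the linear part of $\cG[\xi,\tilde\eta]$ in $(\xi,\tilde\eta)$. Then \eqref{Gj} follows from Proposition \ref{DN}(a), Cauchy's inequalities, and $|\tilde\eta\circ\kappa-\tilde\eta|_5\lesssim\mu^2$. From the definition of $\cG$,
\[
\cG_1w=\dv(\xi|D|w)-|D|(\xi\cdot\nabla w)+G_1(\tilde\eta)w .
\]
Let $k'=k+l$ and $\mathbf e=k/|k|-k'/|k'|$. By \eqref{G1} and $\xi_l=il|l|^{-1}\tilde\eta_l$,
\[
\mathfrak g(l,k)=|k||k'|\Bigl(\frac l{|l|}\cdot\mathbf e-\frac{|\mathbf e|^2}2\Bigr),
\]
and $\mathfrak g=0$ if $k$ or $k'$ vanishes. Since $|\mathbf e|\le2$ and $|\mathbf e|\le2|l|/\max(|k|,|k'|)$, we get \eqref{null}.
\end{proof}

The natural complex unknown is $p+i\Lambda w$. In that unknown, however, the terms in $S$ would lose $\frac32$ derivatives. We therefore cap the weight and set
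\[
\Lambda_*=\min(\Lambda,\mu^{-2}),\qquad u=p+i\Lambda_*w .
\]
Let $P$ be the projection onto the frequencies $|k|\le K_0:=(10\mu)^{-2}$, and let $\cQ u=\cG_1P\Lambda^{-1}\im u$.

\begin{proposition}\label{ueq}
The system \eqref{pw} is equivalent to $u_t+i\Lambda_*u=\cQ u+\cF(t,u)$ for mean-zero $u$, where $\|\cF(t,0)\|_{1,\frac32}\le\epsilon^{M-C}$ and
\[
\|\cF(t,u)-\cF(t,u')\|_{\theta,\frac32}\lesssim\mu^2\|u-u'\|_{\theta,\frac52}\qquad\text{if }\ \|u\|_{\theta,\frac52},\,\|u'\|_{\theta,\frac52}\le2\epsilon^{M/2}.
\]
\end{proposition}

\begin{proof}
By \eqref{pw} and Lemma \ref{coeff},
\begin{align*}
\cF={}&(|D|-\Lambda_*^2)w+\cG_1(I-P)w+\cG_2w-\dv(\mathbf vp)-i\Lambda_*\bigl(\mathbf v\cdot\nabla w+(\mathfrak a-1)p\bigr)\\
&+J\,S_1\circ\kappa+i\Lambda_*\bigl((S_2-BS_1)\circ\kappa\bigr).
\end{align*}
The first line is linear in $u$, and we bound it in $\|\cdot\|_{\theta,\frac32}$ by a constant times $\mu^2\|u\|_{\theta,\frac52}$. Its first term involves only $|k|>\mu^{-4}$, where $w=\mu^2\im u$. For the next two, use \eqref{Gj} and
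\[
\|\Lambda(I-P)w\|_{\theta,2}\le10\mu\|u\|_{\theta,\frac52},\qquad\|\Lambda w\|_{\theta,2}\le\|u\|_{\theta,\frac52}.
\]
The terms containing $p$ are handled by \eqref{prod} and $\Lambda_*\le\Lambda$. For the transport term, split $w=w_1+w_2$ at $|k|=\mu^{-4}$. Then
\[
\|\Lambda_*(\mathbf v\cdot\nabla w)\|_{\theta,\frac32}\le\|\mathbf v\cdot\nabla w_1\|_{\theta,2}+\mu^{-2}\|\mathbf v\cdot\nabla w_2\|_{\theta,\frac32}\lesssim\mu^2\|\Lambda_*w\|_{\theta,\frac52}.
\]

For the second line, note that $\rho=r\circ\kappa=(p/J,\ w+(B\circ\kappa)p/J)$ satisfies $\|\rho\|_{\theta,\frac52}\lesssim L^{1/2}\|u\|_{\theta,\frac52}$. The function $(S+\Res)\circ\kappa$ is the quadratic Taylor remainder of the map $\rho\mapsto\cN^\kappa(\tilde U\circ\kappa+\rho)$. By Proposition \ref{DN}(b), this map is holomorphic and bounded by $\epsilon^{-C}$ in $\|\cdot\|_{\theta,\frac32}$ on the ball $\|\rho\|_{\theta,\frac52}<\delta_0/2$. By Cauchy's inequalities and $\Lambda_*\le\mu^{-2}$, the second line has Lipschitz constant at most $\epsilon^{M/2-C}\le\mu^2$ on the stated ball. At $u=0$ only $\Res\circ\kappa$ remains, and it is controlled by \eqref{a3} and \eqref{prod}. Finally, $\cF$ has mean zero because $S_1$ does.
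\end{proof}

\subsection{The Normal Form Calculation}

It remains to remove $\cQ$, which has size $\mu$. Write $\tilde\eta=\eta^++\eta^-$ with $\eta^+=2^{-1/2}|D|^{1/4}\tilde c$. By \eqref{almostfree}, $\eta^\pm$ has size $\epsilon$ and $e^\pm=\partial_t\eta^\pm\pm i\Lambda\eta^\pm$ has size $\epsilon^2$. We have
\[
\cQ u=\sum_{\sigma_1,\sigma_2}\Op(\eta^{\sigma_1},q_{\sigma_2})u^{\sigma_2},\qquad
q_{\sigma_2}(l,k)=\frac{\sigma_2\,\mathfrak g(l,k)}{2i\,\omega(k)}\,1_{|k|\le K_0}.
\]
Define
\[
\cM u=\sum_{\sigma_1,\sigma_2}\Op(\eta^{\sigma_1},q_{\sigma_1\sigma_2})u^{\sigma_2},\qquad
q_{\sigma_1\sigma_2}=\frac{q_{\sigma_2}(l,k)}{i\bigl(\omega(k+l)-\sigma_1\omega(l)-\sigma_2\omega(k)\bigr)},
\]
with the symbols set to zero if $l$, $k$ or $k+l$ vanishes. Let $\cM'$ be given by the same formula with $e^{\sigma_1}$ in place of $\eta^{\sigma_1}$. On all the frequencies involved, $\Lambda_*=\Lambda$. Hence
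\begin{equation}\label{homol}
(\partial_t+i\Lambda_*)(\cM u)=\cQ u+\cM'u+\cM(u_t+i\Lambda_*u).
\end{equation}

\begin{proposition}\label{NF}
It is overwhelmingly likely that, for $t\le T_\epsilon$, $\theta\le1$ and $0\le s\le3$,
\[
\|\cM u\|_{\theta,s}\le\tfrac12\|u\|_{\theta,s},\qquad
\|\cM u\|_{\theta,s}+\|\cQ u\|_{\theta,s}+\mu^{-1}\|\cM'u\|_{\theta,s}\lesssim\mu\|u\|_{\theta,s+\frac12}.
\]
\end{proposition}

\begin{proof}
By \eqref{null} and Lemma \ref{denom}, with $k'=k+l$,
\[
|q_{\sigma_1\sigma_2}|\lesssim\frac{|l|\min(|k|,|k'|)}{|k|^{1/2}\min(|l|,|k|,|k'|)^{1/2}}\le|l|^{1/2}|k|^{1/2}+|l| .
\]
The null form thus cancels the vanishing of the denominator. For bounded $l$, both $q_{\sigma_2}$ and $q_{\sigma_1\sigma_2}$ are $O(\langle k\rangle^{1/2})$. Apply Lemma \ref{random} to these symbols divided by $\langle k\rangle^{1/2}$. This gives the second estimate, and also
\[
\|\cM u\|_{\theta,s}\le4\mu\|Pu\|_{\theta,s+\frac12}\le4\mu\langle K_0\rangle^{1/2}\|u\|_{\theta,s}\le\tfrac12\|u\|_{\theta,s}.\qedhere
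\]
\end{proof}

In particular $I-\cM$ is invertible. By \eqref{homol}, the remainder equation is equivalent to
\begin{equation}\label{veq}
v_t+i\Lambda_*v=(I-\cM)\cF(t,u)-\cM\cQ u-\cM'u,\qquad v=(I-\cM)u .
\end{equation}
By Propositions \ref{ueq} and \ref{NF}, the right side is Lipschitz in $v$ from $\|\cdot\|_{\theta,\frac52}$ to $\|\cdot\|_{\theta,\frac32}$, with constant $O(\mu^2)$, on the ball $\|v\|_{\theta,\frac52}\le\epsilon^{M/2}$. At $v=0$ it is at most $\epsilon^{M-C}$ in $\|\cdot\|_{1,\frac32}$.

\section{Long-Time Existence and Justification of the Transfer Law}

We use the abstract Cauchy--Kovalevskaya theorem of Nirenberg and Nishida. The dependence on $\beta$ and $R$ in the statement below follows from the case $\beta=R=1$ by rescaling $t$ and $y$.

\begin{theorem}[\cite{Nishida}]\label{CK}
There is an absolute constant $a_0>0$ with the following property. Let $(E_\theta)_{0<\theta\le1}$ be Banach spaces with $E_{\theta'}\subset E_\theta$ and $\|\cdot\|_\theta\le\|\cdot\|_{\theta'}$ for $\theta<\theta'$. Suppose that, for all $\theta<\theta'$, the map $F$ is continuous from $[0,T]\times\{\|y\|_{\theta'}<R\}$ to $E_\theta$, and
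\[
\|F(t,y)-F(t,y')\|_\theta\le\frac{\beta\|y-y'\|_{\theta'}}{\theta'-\theta},\qquad
\|F(t,0)\|_\theta\le\frac{\beta R}{1-\theta}.
\]
Then $y_t=F(t,y)$, $y(0)=0$ has a solution which is $C^1$ with values in $\{\|y\|_\theta<R\}$ for those $t\in[0,T]$ with $t<a_0(1-\theta)/\beta$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $A\ge4\gamma+20$. Choose $M$ large in terms of $A$ and $\gamma$, and then $N$ large enough for Propositions \ref{approx} and \ref{spectrum}. Let $\mathcal E$ be the event on which the conclusions of Propositions \ref{approx} and \ref{NF} hold. Its probability is at least $1-\epsilon^A$.

Let $E_\theta$ be the real Banach space of complex mean-zero functions with norm $\|\cdot\|_{\theta,\frac52}$. The group $e^{it\Lambda_*}$ is isometric on all our spaces, and $\|f\|_{\theta,\frac52}\lesssim(\theta'-\theta)^{-1}\|f\|_{\theta',\frac32}$. By \eqref{veq}, the equation for $y=e^{it\Lambda_*}v$ satisfies the hypotheses of Theorem \ref{CK} on $[0,T_\epsilon]$, with $R=\epsilon^{M/2}$ and $\beta$ a constant multiple of $\mu^2$. Since $\mu^2T_\epsilon=\epsilon^{\iota/2}\to0$, there is a solution on all of $[0,T_\epsilon]$, and
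\[
\|u(t)\|_{\frac12,\frac52}\le2\epsilon^{M/2}.
\]
Undoing the changes of unknowns gives a real solution $U=\tilde U+r$ of \eqref{WW}. It is analytic in $x$, has the data \eqref{data}, and satisfies $\|r\|_{H^3}\le\epsilon^{M/2-C}\le\epsilon^A$. This proves (a) and (b).

On $\mathcal E$ we therefore have $|c_{k_L}-\tilde c_{k_L}|\lesssim\epsilon^A$, while $\E|\tilde c_{k_L}|^4\lesssim1$ by \eqref{wick}. By the Cauchy--Schwarz inequality,
\[
|n_\epsilon(t,k_L)-\tilde n(t)|\lesssim\epsilon^{-2}L^2\bigl(\epsilon^A+\epsilon^{A/2}\bigr)\lesssim\epsilon^8,\qquad0\le t\le T_\epsilon .
\]
Part (c) now follows from Proposition \ref{spectrum}.
\end{proof}

\end{document}
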